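\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bx}{\mathbf x}
\newcommand{\bs}{\mathbf s}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bg}{\mathbf g}
\newcommand{\br}{\mathbf r}
\newcommand{\co}{\colon\,}
\newcommand{\psc}{positive scalar curvature}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\newenvironment{demo}{\par\noindent{\em Proof}. }{$\square$\par\medskip}
\newenvironment{defn}{\begin{defin}\em}{\end{defin}}
\newenvironment{quest}{\begin{question}\em}{\end{question}}
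\newenvironment{rem}{\begin{remk}\em}{\end{remk}}
\numberwithin{equation}{section}

\begin{document}
\title{Mapping cones and positive scalar curvature\\
on manifolds whose fundamental group\\ is a finite $2$-group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\footnotetext{Mathematics Subject Classification (MSC2020): Primary
53C21. Secondary 57R15, 55N22, 20J06.}
\maketitle

\begin{abstract}
A singularity can be recorded by a mapping cone instead of a collapse.
We use such cones, which resemble Rosenberg's model of a $\bZ/k$-manifold
with real projective spaces in place of the $k$ points, to construct
metrics. We prove that for every finite $2$-group $G$, every closed
manifold of sufficiently large dimension with fundamental group $G$
and non-spin universal cover admits a metric of \psc. The manifold
need not be orientable. This is the totally non-spin case of the
Gromov-Lawson-Rosenberg Conjecture for $G$, apart from finitely many
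dimensions. For an arbitrary finite group, we reduce the problem in
large dimensions to the covers belonging to the odd Sylow subgroups.
\end{abstract}

\section{Introduction}\label{sec:intro}

A closed manifold is called \emph{totally non-spin} if its universal
cover has no spin structure. Gromov and Lawson \cite{GL} showed that
the simply connected ones all admit metrics of {\psc} in dimensions
$\ge 5$. The Gromov-Lawson-Rosenberg Conjecture (see \cite{RosSurv})
predicts the same when the fundamental group is finite. Groups with
periodic cohomology were studied by Kwasik-Schultz \cite{KS} and, in
the spin case, by Botvinnik-Gilkey-Stolz \cite{BGS}. Later, Botvinnik
and Rosenberg \cite{BR1,BR2} treated oriented manifolds with
elementary abelian Sylow subgroups, apart from the ``toral'' classes
(see \cite{Han16} for a correction at odd primes). Joachim \cite{Joa}
settled the toral classes of elementary abelian $2$-groups. Hanke
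\cite{Han21} then handled atoral manifolds whose fundamental group is
abelian of odd order, which solved Problem 5.11 of \cite{BR1} for odd
primes. These proofs rest on knowing the homology of the group
explicitly. As far as we know, there has been no result for general
$2$-groups, or even for general abelian $2$-groups.

We do without that knowledge. One of our constructions resembles one in
Rosenberg's paper \cite{Ros} on $\bZ/k$-manifolds. There the $k$ sheets at the boundary are kept
apart and only declared equivalent. The resulting algebra of a point
is the mapping cone of $\bC\to M_k(\bC)$, so the singularity turns
into a coefficient group, in which an obstruction to {\psc} can be
computed. We use topological mapping cones to prove existence.
We attach a mapping cone to each of several singularity types whose
links have \psc, and show that the resulting coefficient group
\emph{vanishes} in the degree at hand. No operator algebras are
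needed.

Our main result (Corollary \ref{cor:main}) is that \emph{for each
finite $2$-group $G$ there is an $N$ such that every closed totally
non-spin manifold of dimension $\ge N$ with fundamental group $G$
admits a metric of \psc}. More generally, for any finite group the
prime $2$ causes no obstruction in large dimensions (Theorem
\ref{thm:sylow}). Together with Hanke's theorem, this gives the same
conclusion for every finite group whose odd Sylow subgroups are
abelian. We do not prove the whole conjecture: finitely many
dimensions are left open for each group, and spin manifolds are not
treated.

The proof has three steps. In large degrees, the homology of $G$ comes
from finitely many bundles with fiber $(\RP^\infty)^s$ over finite
complexes. A family of projective spaces built from reflections
accounts for a whole interval of cells of $\RP^\infty$, and such
intervals can be placed so that very few cells are missed. Finally,
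the missed cells of the $s$ factors can be arranged never to add up to
the given dimension, so that at every point of a cycle at least one
factor supplies positive curvature.

\section{The Mapping Cone of a Fibered Singularity}\label{sec:cone}

We begin by fixing notation for bordism of manifolds that may be
non-orientable.

\begin{defn}\label{def:bordism}
Let $X$ be a space and let $L$ be a real line bundle on $X$, with
$w=w_1(L)$. Then $\Omega_n(X;w)$ is the bordism group of closed
$n$-manifolds $f\co M\to X$ equipped with an isomorphism
$\det TM\cong f^*L$. Equivalently,
\[
\Omega_n(X;w)=\pi_n(\MSO\wedge X^{L-1}),
\]
where $X^{L-1}$ is the Thom spectrum. Here $L-1$ may be replaced by any
virtual bundle of rank $0$ with determinant $L$. The fundamental class
gives a map $u\co\Omega_n(X;w)\to H_n(X;\bZ^w)$. The classes
represented by manifolds of {\psc} form a subgroup $\Omega_n^+(X;w)$.
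\end{defn}

Now fix a finite complex $B$. By a spectrum over $B$ we mean a
parametrized spectrum, that is, a functor from the $\infty$-groupoid
$B$ to spectra. Smash products and mapping cones are formed fiberwise,
and $\int_B$ denotes the homotopy colimit over $B$.

\begin{defn}\label{def:family}
Let $X\to B$ be a fibration and $L$ a real line bundle on $X$. A
\emph{positive family} over $(X,L)$ consists of:
\begin{enumerate}
\item a fibration $S\to B$ and a real line bundle $\Lambda$ on $S$;
\item a bundle $\pi\co E\to S$, whose fiber is a closed manifold $F$
with a metric $h$ of \psc, and whose structure group is a compact
group of isometries of $h$;
\item a map $f\co E\to X$ over $B$ and an isomorphism
$\det T_vE\otimes\pi^*\Lambda\cong f^*L$, where $T_vE$ is the vertical
tangent bundle.
\end{enumerate}
We also allow disjoint unions of such data, with varying fibers.

Let $\bx$ and $\bs$ be the spectra over $B$ given by
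$b\mapsto (X_b)^{L-1}$ and
$b\mapsto\Sigma^{\dim F}(S_b)^{\Lambda-1}$. The Pontryagin-Thom
collapse along the fibers of $\pi$, the Thom isomorphism provided by
(3), and the map $f$ compose to give a map of $\MSO$-modules over $B$,
\[
\tau\co\MSO\wedge\bs\longrightarrow\MSO\wedge\bx .
\]
This is the bordism transfer, as used in \cite{Stolz}. It sends a
manifold mapping to $S$ to the total space of the induced bundle. The
\emph{cone of the family} is the mapping cone $\bc$ of $\tau$.
\end{defn}

If we ignored curvature and took $F$ to be $k$ points, $\tau$ would be
multiplication by $k$, and $\bc$ would be the bordism spectrum of
$\bZ/k$-manifolds. This is the counterpart of the cone in \cite{Ros}.
To deal with several singularity types at once, we smash their cones
together.

\begin{defn}\label{def:Q}
Let $X=X_1\times_B\cdots\times_BX_s$ be a fiber product of fibrations.
Let $L=L_0\otimes L_1\otimes\cdots\otimes L_s$, where $L_0$ comes from
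$B$ and $L_i$ from $X_i$, and put $w=w_1(L)$. Suppose we are given a
positive family $E_i\to S_i$ over each $(X_i,L_i)$, with cone $\bc_i$.
Set
\[
Q=\int_B S^{L_0-1}\wedge\bc_1\wedge_{\MSO}\cdots\wedge_{\MSO}\bc_s .
\]
The maps $q_i\co\MSO\wedge\bx_i\to\bc_i$ induce a map
$q\co\Omega_n(X;w)\to\pi_n(Q)$.
\end{defn}

For $I\subseteq\{1,\dots,s\}$, let $S_I$ be the fiber product over $B$
of the $S_i$ with $i\in I$ and the $X_j$ with $j\notin I$. Thus
$S_\emptyset=X$.

\begin{prop}\label{prop:corners}
Suppose $q[M]=0$. Then there are compact manifolds with corners
$Z_I\to S_I$ with the following properties. The boundary of $Z_I$ is a
union of faces $\partial_jZ_I$, $j\notin I$, together with a disjoint
copy of $M$ if $I=\emptyset$. The face $\partial_jZ_I$ is the total
space of the pullback of $E_j$ to $Z_{I\cup\{j\}}$, with the induced
map to $S_I$ and the induced twisted orientation. These identifications
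agree on the corners, so that $\bigcap_{i\in I}\partial_iZ_\emptyset$
is the fiber product over $Z_I$ of the pullbacks of the $E_i$,
$i\in I$.
\end{prop}
\begin{demo}
Smashing the $s$ transfers together and applying
$\int_BS^{L_0-1}\wedge(-)$ gives a cube of spectra with total cofiber
$Q$. Its vertex at $I$ is a twisted oriented bordism spectrum of $S_I$,
up to suspension, and its edge from $I\cup\{j\}$ to $I$ is the transfer
for the pullback of $E_j$. A null-homotopy of $q[M]$ amounts to a map,
for each $I$, from a suspension of $[0,1]^{\{1,\dots,s\}\smallsetminus I}$
to the vertex at $I$. On the face $t_j=1$ this map is the transfer of
the map at $I\cup\{j\}$. On the faces $t_j=0$ it is constant. For
$I=\emptyset$ there is one further boundary component, which carries
$[M]$.

Make these maps transverse to the zero sections, by descending
induction on $I$. The transfer of a transverse map is transverse, and
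its zero set is the total space of the induced bundle. So at each step
the map is already transverse on the boundary and need only be changed
in the interior. The zero sets are the $Z_I$.
\end{demo}

The $Z_I$ form a bordism with fibered singularities (cf.\ \cite{Baas}
and \cite{BR3}). When the bundles are products, the next result goes
back to Jung; see \cite{RS}, \cite{Fuh} and \cite{Han21}. The way the
fibers are shrunk below is borrowed from \cite{CG}.

\begin{prop}\label{prop:kernel}
The kernel of $q$ is contained in $\Omega^+_n(X;w)$.
\end{prop}
\begin{demo}
Take the $Z_I$ of Proposition \ref{prop:corners}. Choose collar
coordinates $t_j\in[0,1)$ for the faces, compatible with all the bundle
projections, and put $t_j=1$ outside the $j$-th collar. By descending
induction on $I$, choose a metric on $Z_I$, and connections on the
bundles $E_i$ over $Z_I$ for $i\in I$, as follows. All data are of
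product form on the collars. Over $\partial_jZ_I$, the connections are
pulled back from $Z_{I\cup\{j\}}$, and the metric is the connection
metric of $E_j$ over $Z_{I\cup\{j\}}$ with fiber $(F_j,h_j)$. On a
corner $\partial_iZ_I\cap\partial_jZ_I$, both prescriptions give the
connection metric with fiber $F_i\times F_j$. So they are consistent,
and they extend over $Z_I$.

Let $\rho\ge0$ be a smooth function on $[0,1]$ with $\rho(0)>1$, with
$\rho'<0$ on $[0,\frac12)$, and with $\rho=0$ on $[\frac12,1]$. Then
\[
M'=\Bigl\{\textstyle\sum_j\rho(t_j)=1\Bigr\}\subset Z_\emptyset
\]
is a smooth closed hypersurface, bordant to $M$ over $X$. Consider a
point of $M'$, and let $I$ be the set of $i$ with $t_i<1$ there. Near
this point, $M'$ is a bundle with fiber $\prod_{i\in I}F_i$ over a
hypersurface in $Z_I\times[0,1)^I$, and the induced metric is a
connection metric.

Choose a smooth $\varphi\co[0,1]\to[0,1]$ equal to $1$ on $[0,\frac12]$
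and to $0$ on $[\frac34,1]$. For $0<\delta<1$, multiply lengths along
$F_j$ by $f_j=\delta^{\varphi(t_j)}$. This defines a smooth metric
$g_\delta$ on $M'$. In the local description above, the base metric
does not depend on $\delta$, and the $f_i$ are functions on the base.
By O'Neill's formula (\cite{Besse}, 9.37), the scalar curvature of
$g_\delta$ is the sum of four contributions:
\begin{itemize}
\item the scalar curvature of the base;
\item the fiber term $\sum_{i\in I}f_i^{-2}\operatorname{scal}(h_i)$;
\item curvature terms of the connections, which are bounded since
$f_i\le1$;
\item terms linear in the $\Delta\log f_i$ or quadratic in the
$d\log f_i$.
\end{itemize}
At each point of $M'$ some $t_i$ is less than $\frac12$, and then
$f_i=\delta$. By compactness there are constants $c,C>0$ with
\[
\operatorname{scal}(g_\delta)\ge c\,\delta^{-2}-C(1+|\log\delta|)^2 .
\]
This is positive for small $\delta$.
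\end{demo}

\section{Two Kinds of Singularities}\label{sec:two}

In this section and the next, all spectra are localized at $2$, and
$H=H\bZ_{(2)}$. Localization is exact, so Proposition
\ref{prop:kernel} remains true after localizing.

We use the following theorem of Mahowald \cite{Mah} (see also
\cite{CMT}). Let $\Omega^2S^3\to BO$ be the double loop map that is
non-trivial on $\pi_1$. Then the Thom spectrum of its lift
$\Omega^2(S^3\langle3\rangle)\to BSO$ to universal covers is,
$2$-locally, $H$. Hence there is a map of $E_2$-ring spectra
\[
\sigma\co H\longrightarrow\MSO .
\]
Its composite with the truncation $u\co\MSO\to H$ is the identity. Thus
every $\MSO$-module is an $H$-module, and $\MSO\simeq H\vee J$ as an
$H$-module, where $J$ is the fiber of $u$. Since $\sigma$ is an
$E_2$-map, the functor $\MSO\wedge_H(-)$ from $H$-modules to
$\MSO$-modules is monoidal (\cite{Lurie}, \S4.8.5 and \S5.1.2).

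Our first family will absorb $J$.

\begin{defn}\label{def:coeff}
Every oriented bordism class of positive dimension contains a manifold
of {\psc} \cite{GL}. In each positive dimension, choose such manifolds
$P$ representing a basis of a complement to the torsion in
$\Omega_*^{SO}$. Also, for each even $m\ge2$, consider the universal
$\CP^m$-bundle over $B\bZ/2$ for the action by complex conjugation.
This action preserves the orientation and the Fubini-Study metric. The
transfers of these bundles give a map of $\MSO$-modules
\[
\br=\bigvee_P\Sigma^{\dim P}\MSO\ \vee
\bigvee_{m}\Sigma^{2m}\MSO\wedge B\bZ/2_+\longrightarrow\MSO .
\]
The \emph{coefficient family} over $(X,L)$ is the product of these
bundles with $X$, with $\Lambda=L$ and with $f$ the projection to $X$.
Its transfer is $\br\wedge\bx\to\MSO\wedge\bx$.
\end{defn}

\begin{prop}\label{prop:coeff}
The map $J\to\MSO$ lifts to $\br$ as a map of $H$-modules.
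\end{prop}
\begin{demo}
We first show that $\pi_d\br\to\pi_d\MSO$ is split surjective for
$d>0$. The manifolds $P$ take care of the free part.

For the torsion we use Wall's results \cite{Wall}. Let $\mathcal W$ be
the algebra of unoriented bordism classes of manifolds whose $w_1$ is
pulled back from $S^1$. Let $\partial\co\mathcal W\to\Omega^{SO}_*$
take the inverse image of a regular value in $S^1$. The torsion of
$\Omega_*^{SO}$ has exponent $2$ and equals the image of $\partial$.
The algebra $\mathcal W$ is generated by the $\CP^{2^j}$ with $j\ge1$,
by Dold manifolds $S^a\times_{\bZ/2}\CP^m$ with $a$ odd and $m\ge2$
even, and by the mapping tori of the involutions of these Dold
manifolds induced by a reflection of $S^a$.

Each of these generators is a $\CP^m$-bundle as in Definition
\ref{def:coeff}, over a base whose $w_1$ is pulled back from $S^1$.
The same is therefore true of each monomial of positive degree. Let
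$Z\to B\bZ/2$ be the base of such a monomial, and let $Z'\subset Z$ be
the inverse image of a regular value. Then $\partial$ of the monomial
is the transfer of $[Z']\in\Omega^{SO}_*(B\bZ/2)$. Cutting $Z$ along
$Z'$ shows that $2[Z']=0$. So the torsion has a basis whose members
lift to elements of order $2$, and we get the splitting.

Since $\br$ is connected, $\br\to\MSO$ factors $H$-linearly through
$J$. Every $H$-module is a wedge of shifted Eilenberg-Mac\,Lane
modules. Hence the splitting on homotopy groups is induced by an
$H$-linear map $J\to\br$. The composite $J\to\br\to J$ is an
equivalence, and we precompose with its inverse.
\end{demo}

The total space of a bundle in a positive family has \psc, so we
recover the $2$-primary part of a theorem of Jung and Stolz (see
\cite{RS}, Theorem 4.11), with twisted coefficients.

\begin{cor}\label{cor:hurewicz}
For any $X$ and $w$, the kernel of
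$u\co\Omega_n(X;w)_{(2)}\to H_n(X;\bZ_{(2)}^w)$ is contained in
$\Omega^+_n(X;w)_{(2)}$.
\end{cor}

Our second family lives over bundles with fiber $\RP^\infty$. We write
$\lambda$ for the tautological line bundle, and $P(V)$ for the space of
\emph{real} lines in $V$.

\begin{defn}\label{def:standard}
An \emph{even factor} over $B$ is a bundle with fiber $P(\bC^\infty)$
and structure group $S^1/\{\pm1\}$, acting by scalars, together with
the trivial line bundle. An \emph{odd factor} is $B\times\RP^\infty$
together with the line bundle $\lambda$. A \emph{standard space} is a
pair $(X,w)$ as in Definition \ref{def:Q} in which $s\ge1$ and each
$(X_i,L_i)$ is an even or odd factor.
\end{defn}

\begin{defn}\label{def:reflection}
Let $k\ge3$, and let $l$ be even with $0\le l\le k$. Take $V=\bR^k$ and
a subspace $U\subseteq V$ of dimension $l$. For a line
$\ell\subseteq U$ and $0\le\theta\le\pi$, put
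\[
\nu(\theta,\ell)=\ell^\perp\oplus
\{(\cos\theta\cdot v,\ \sin\theta\cdot v)\mid v\in\ell\}
\ \subseteq\ V\oplus U,
\]
where $\ell^\perp$ is the orthogonal complement of $\ell$ in $V$. Let
$\Gamma$ be the subspace of the Grassmannian consisting of $V$ and all
the $\nu(\theta,\ell)$. Since $\nu(0,\ell)=\nu(\pi,\ell)=V$, for $l>0$
we have
\[
\Gamma\cong(\RP^1\times P(U))/(\ast\times P(U)).
\]
For $l=0$, $\Gamma$ is a point. The tautological bundle $\nu$ on
$\Gamma$ is obtained by clutching with the reflections in the lines
$\ell$. (These reflections are familiar from the cell structure of the
orthogonal group.)

Let $E=P(\nu)\to\Gamma$. Its fibers are round copies of $\RP^{k-1}$,
which have \psc, and there is a tautological map
$f\co E\to P(V\oplus U)\subset\RP^\infty$. From
$T_vE\oplus\bR\cong\operatorname{Hom}(\lambda,\nu)$ we get
\[
\det T_vE\otimes\det\nu\cong\lambda^{k}.
\]

If $k$ is odd, the product of these data with $B$ is a positive family
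over the odd factor, with $\Lambda=\det\nu$. If $k$ is even, take
$U\subseteq V$ and $V\oplus U$ to be complex subspaces of $\bC^\infty$.
Then $S^1$ acts on all the data, and $-1$ acts trivially on $\Gamma$,
$E$, $\det\nu$ and $\lambda^k$. Also $\lambda^k$ is equivariantly
trivial. Passing to associated bundles over $B$ gives a positive family
over any even factor. In both cases we call it the \emph{reflection
family of type $(k,l)$}.
\end{defn}

\begin{prop}\label{prop:reflection}
The group $H_j(\Gamma;\bF_2)$ is $\bF_2$ for $0\le j\le l$ and is zero
otherwise. For $0\le j\le l$, the transfer
\[
f_*\pi^!\co H_j(\Gamma;\bF_2)\longrightarrow
H_{j+k-1}(\RP^\infty;\bF_2)
\]
is an isomorphism.
\end{prop}
\begin{demo}
We may assume $l>0$. Let $\mu$ be the tautological line bundle on
$\RP^1$, and put $y=w_1(\mu)$ and $a=w_1(\ell)$. The mod $2$ cohomology
of $\Gamma$ injects into that of $\RP^1\times P(U)$, with basis $1$ and
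$ya^{j-1}$ for $1\le j\le l$. The bundle $\nu$ pulls back to
$\ell^\perp\oplus(\ell\otimes\mu)$. Since $y^2=0$, its dual
Stiefel-Whitney class is
\[
\overline w(\nu)=\frac{1+a}{1+a+y}=1+y+ya+\cdots+ya^{l-1}.
\]
Integration over the fibers of $P(\nu)$ sends $w_1(\lambda)^{j+k-1}$ to
$\overline w_j(\nu)$, which is non-zero for $0\le j\le l$. This is the
dual of the assertion.
\end{demo}

\begin{rem}
Over a fixed factor, $k$ has a fixed parity and $l$ is even. So the
intervals $[k-1,k-1+l]$ cannot fit together exactly: between two
disjoint ones at least one degree is missed. We will choose which
degrees are missed.
\end{rem}

\section{Three representation theorems}\label{sec:rep}

\begin{thm}\label{thm:standard}
Let $(X,w)$ be a standard space with $s$ factors, and let $b=\dim B$.
Choose $m\ge2$ with
\begin{equation}\label{eq:m}
s^2(m+1)^s(b+s+1)<2^{m-1}.
\end{equation}
If $n>2^ms+b+s$, then
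$u\co\Omega_n^+(X;w)_{(2)}\to H_n(X;\bZ^w_{(2)})$ is surjective.
\end{thm}
\begin{demo}
\emph{Step 1: the choice of singularities.}
Let $D=\{0,2,4,8,\dots,2^m\}$, a set with $m+1$ elements. Let $\Sigma$
be the set of sums of $s$ elements of $D$ and one integer in $[0,b+s]$.
Then $|\Sigma|\le(m+1)^s(b+s+1)$, and every element of $\Sigma$ is less
than $n$. We claim there is an even $r$ with $2^m<r\le2^{m+1}$ and
\begin{equation}\label{eq:avoid}
n\not\equiv e+jr\pmod{2^m}\qquad
\text{for all } e\in\Sigma \text{ and } 1\le j\le s .
\end{equation}
Indeed, each pair $(e,j)$ excludes at most $s$ residues for $r$. There
are $2^{m-1}$ candidates, so the claim follows from (\ref{eq:m}).

For an even factor, let $d_0<d_1<\cdots$ be the sequence
\[
2,\ 4,\ 8,\ \dots,\ 2^m,\ r,\ r+2^m,\ r+2\cdot2^m,\ \dots .
\]
For an odd factor, add $1$ to every term. In both cases
$d_{j+1}\le2d_j+4$. So for each $j$ there is a reflection family over
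this factor of type
\[
(k,l)=(d_j+2,\ d_{j+1}-d_j-2).
\]
By Proposition \ref{prop:reflection}, its transfer accounts for exactly
the degrees strictly between $d_j$ and $d_{j+1}$. Over $X_i$ we take
the disjoint union of all these reflection families and the coefficient
family. Let $\bc_i$ be its cone, and let $Q$ and $q$ be as in
Definition \ref{def:Q}.

\smallskip
\emph{Step 2: a homological cone.}
Let $\tau_i\co\MSO\wedge\bg_i\to\MSO\wedge\bx_i$ be the transfer of the
reflection families alone. Consider the map of $H$-modules over $B$
\[
\overline\tau_i=(u\wedge1)\,\tau_i\,(\sigma\wedge1)\co
H\wedge\bg_i\longrightarrow H\wedge\bx_i ,
\]
and let $\bd_i$ be its mapping cone. Since $u$ is a ring map and
$u\sigma=1$, we have $\overline\tau_i\simeq H\wedge_{\MSO}\tau_i$. This
is the transfer in twisted homology. By Proposition
\ref{prop:reflection}, on each fiber it is injective mod $2$. The mod
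$2$ homotopy of a fiber of $\bd_i$ is therefore concentrated in the
degrees $0,\dots,d_0$ and $d_1,d_2,\dots$. Each of these degrees is,
after subtracting $0$ or $1$, either in $D$ or of the form $r+2^mt$
with $t\ge0$.

Put
\[
\overline Q=\int_BS^{L_0-1}\wedge\bd_1\wedge_H\cdots\wedge_H\bd_s .
\]
Apply the K\"unneth theorem on the fibers, and filter by the skeleta of
$B$. We find that the mod $2$ homotopy of $\overline Q$ is concentrated
in degrees $e+jr+2^mt$, where $e\in\Sigma$, $0\le j\le s$, and $t=0$ if
$j=0$. By (\ref{eq:avoid}), and since $n$ exceeds every element of
$\Sigma$, the number $n$ is not of this form. The homotopy groups of
$\overline Q$ are finitely generated over $\bZ_{(2)}$. Hence
\begin{equation}\label{eq:vanish}
\pi_n(\overline Q)=0 .
\end{equation}

\emph{Step 3: comparison of the cones.}
The map $1-\sigma u$ from $\MSO$ to itself factors $H$-linearly through
$J$, and hence through $\br$ by Proposition \ref{prop:coeff}. We
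included the coefficient family in $\bc_i$, so
$q_i\simeq q_i(\sigma u\wedge1)$ as maps of $H$-modules over $B$. We
also included the reflection families, so $q_i\tau_i\simeq0$. Therefore
\[
q_i(\sigma\wedge1)\,\overline\tau_i
=q_i(\sigma u\wedge1)\,\tau_i\,(\sigma\wedge1)
\simeq q_i\tau_i(\sigma\wedge1)\simeq0 .
\]
Thus $q_i(\sigma\wedge1)$ factors $H$-linearly through $\bd_i$. By
adjunction, $q_i$ factors as a map of $\MSO$-modules over $B$:
\[
\MSO\wedge\bx_i=\MSO\wedge_H(H\wedge\bx_i)\longrightarrow
\MSO\wedge_H\bd_i\longrightarrow\bc_i .
\]
Smash these factorizations together over $\MSO$, and use that
$\MSO\wedge_H(-)$ is monoidal. After applying
$\int_BS^{L_0-1}\wedge(-)$, we see that the composite
\[
H_n(X;\bZ_{(2)}^w)\xrightarrow{\ \sigma\ }\Omega_n(X;w)_{(2)}
\xrightarrow{\ q\ }\pi_n(Q)
\]
factors through $\pi_n(\overline Q)$. It is zero by (\ref{eq:vanish}).
So for each homology class $z$, Proposition \ref{prop:kernel} gives
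$\sigma(z)\in\Omega_n^+(X;w)_{(2)}$. Since $u\sigma(z)=z$, this proves
the theorem.
\end{demo}

The next theorem is an integral relative of the detection theorem of
Henn, Lannes and Schwartz \cite{HLS}. The proof uses Quillen's method
\cite{Qui} of passing to a torus and localizing. We write
$Y_{hG}=EG\times_GY$.

\begin{thm}\label{thm:reduction}
Let $G$ be a finite group, $Y$ a finite $G$-CW complex, and
$w\in H^1(Y_{hG};\bZ/2)$. There are finitely many standard spaces
$(X_\alpha,w_\alpha)$, and maps $X_\alpha\to Y_{hG}$ pulling $w$ back
to $w_\alpha$, such that
\[
\bigoplus_\alpha H_n(X_\alpha;\bZ_{(2)}^{w_\alpha})\longrightarrow
H_n(Y_{hG};\bZ_{(2)}^w)
\]
is surjective for all large $n$.
\end{thm}
\begin{demo}
Unless otherwise stated, coefficients are in the pullback of
$\bZ_{(2)}^w$. Embed $G$ in $U(d)$, and let $T\subset U(d)$ be the
diagonal torus. Then $\widehat Y=Y\times_GU(d)$ has the equivariant
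homotopy type of a finite $T$-CW complex with finite isotropy groups.
Moreover,
\[
\widehat Y_{hT}\simeq(Y\times U(d)/T)_{hG}
\]
is the flag bundle of a complex vector bundle over $Y_{hG}$. Its
projection is surjective on homology, by the Leray-Hirsch theorem. So
it suffices to treat $\widehat Y_{hT}$.

Let $R=H^*(BT;\bZ_{(2)})=\bZ_{(2)}[x_1,\dots,x_d]$. For any finite
$T$-complex $W$ over $\widehat Y$, the Serre spectral sequence shows
that $H^*(W_{hT})$ is a finitely generated $R$-module. It is finite in
each large degree, because the isotropy groups are finite. Put
$K=H^*(\widehat Y_{hT})$.

Fix an associated prime $\fp$ of $K$. Let $\Xi$ be the group of
characters $\chi$ of $T$ with $c_1(\chi)\in\fp$. If $2\in\fp$, then
$\Xi$ contains the square of every character. If $2\notin\fp$,finiteness in large degrees forces all $x_i\in\fp$, and $\Xi$ contains
every character. In either case the common kernel $A$ of the characters
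in $\Xi$ is an elementary abelian $2$-group, and $\Xi$ is the character
group of $T/A$.

Suppose a closed subgroup $C\subseteq T$ does not contain $A$. Then
some character $\chi$ is trivial on $C$ but not on $A$. The class
$c_1(\chi)$ is not in $\fp$, and it annihilates the cohomology of $BC$
with any coefficients. By induction on cells, restriction is an
isomorphism
\[
K_\fp\cong H^*\bigl((\widehat Y^A)_{hT}\bigr)_\fp .
\]

Let $K'\subseteq K_\fp$ be the submodule of elements killed by a power
of $\fp$. It has finite length. Let $\psi_1,\dots,\psi_d$ be a basis of
$\Xi$, and write $S(a\psi)$ for the unit sphere in the sum of $a$
copies of $\psi$. By the Gysin sequence, the kernel of the pullback
from $\widehat Y^A$ to $\widehat Y^A\times S(a\psi_1)$, localized at
$\fp$, is $c_1(\psi_1)^aK_\fp$. Since $c_1(\psi_1)\in\fp$, Krull's
intersection theorem shows that this kernel meets $K'$ trivially when
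$a$ is large. Repeat the argument with $\psi_2,\dots,\psi_d$. We obtain
\[
W_\fp=\widehat Y^A\times S(a_1\psi_1)\times\cdots\times S(a_d\psi_d)
\]
such that $K'$ injects into $H^*((W_\fp)_{hT})_\fp$.

We claim that $K\to\bigoplus_\fp H^*((W_\fp)_{hT})$ is injective, where
the sum is over the finitely many associated primes of $K$. Otherwise
the kernel would contain an element whose annihilator is one of these
primes $\fp$. That element would give a non-zero element of the
corresponding $K'$ mapping to zero, a contradiction. In large degrees
all the groups are finite and
$H^{n+1}=\operatorname{Hom}(H_n,\bQ/\bZ)$. So
\[
\bigoplus_\fp H_n((W_\fp)_{hT})\longrightarrow H_n(\widehat Y_{hT})
\]
is surjective for large $n$.

It remains to identify these spaces. On $W=W_\fp$, the group $A$ acts
trivially and $T/A$ acts freely. So $B=W/(T/A)$ has the homotopy type
of a finite complex. Treating its components separately, we may assume
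$B$ is connected. If $A$ is trivial, then $W_{hT}\simeq B$ contributes
nothing in large degrees, and we discard it.

Otherwise, choose characters $\chi_1,\dots,\chi_s$ of $T$ that restrict
to a basis of $\operatorname{Hom}(A,\pm1)$. The product
$\prod_iS(\infty\chi_i)$ is contractible, and $A$ acts freely on it.
Hence
\[
W_{hT}\simeq W\times_{T/A}\prod_{i=1}^sP(\bC^\infty),
\]
where $T/A$ acts on the $i$-th factor through
$\chi_i\co T/A\to S^1/\{\pm1\}$. This is a fiber product
$X_1\times_B\cdots\times_BX_s$ of even factors.

If $w$ vanishes on the fiber $BA$, it is pulled back from $B$, and we
have a standard space. If not, choose $\chi_1$ so that its restriction
to $A$ is the restriction of $w$. Then $w$ defines a map
$W_{hT}\to\RP^\infty$. Together with the projections to
$X_2,\dots,X_s$, this gives a fiber homotopy equivalence
\[
W_{hT}\longrightarrow
(B\times\RP^\infty)\times_BX_2\times_B\cdots\times_BX_s ,
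\]
under which $w$ corresponds to $w_1(\lambda)$. This is a standard space
with one odd factor.
\end{demo}

\begin{thm}\label{thm:borel}
Let $G$ be a finite group and $Y$ a finite $G$-CW complex. There is an
$N$ such that, for all $n\ge N$ and all $w\in H^1(Y_{hG};\bZ/2)$,
\[
\Omega^+_n(Y_{hG};w)_{(2)}=\Omega_n(Y_{hG};w)_{(2)} .
\]
\end{thm}
\begin{demo}
There are only finitely many $w$, so fix one. Take $n$ large enough for
Theorem \ref{thm:reduction} to apply, and for Theorem
\ref{thm:standard} to apply to each $X_\alpha$. Then for any $x$ in
$\Omega_n(Y_{hG};w)_{(2)}$, there is an $x'$ in
$\Omega^+_n(Y_{hG};w)_{(2)}$ with $u(x')=u(x)$. By Corollary
\ref{cor:hurewicz}, $x-x'$ lies in $\Omega^+_n(Y_{hG};w)_{(2)}$ as
well.
\end{demo}

\section{Applications to \psc}\label{sec:psc}

We now return to the problem of the introduction.

\begin{quest}\label{quest:psc}
Let $M$ be a closed connected totally non-spin manifold of dimension
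$\ge5$ with finite fundamental group. Does $M$ admit a metric of \psc?
\end{quest}

The link with bordism is the following consequence of the surgery
theorem. See \cite{GL} and \cite{RS}, and \cite{EF} for arbitrary
tangential structures.

\begin{thm}[Bordism Theorem]\label{thm:bordism}
Let $M^n$, $n\ge5$, be a closed connected totally non-spin manifold
with fundamental group $\pi$. Regard $w=w_1(M)$ as a class in
$H^1(B\pi;\bZ/2)$. Then $M$ admits a metric of {\psc} if and only if
the class of the classifying map $M\to B\pi$ lies in
$\Omega_n^+(B\pi;w)$.
\end{thm}

Write $\mathcal O_n(X;w)=\Omega_n(X;w)/\Omega_n^+(X;w)$. For $X$ of
finite type this group is finitely generated, so an element of it
vanishes if it vanishes at every prime. To handle the odd primes we
recall a standard transfer argument (cf.\ \cite{KS}).

\begin{prop}\label{prop:transfer}
Let $X$ be of finite type, and let $f\co X'\to X$ be a finite covering
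of degree prime to $p$. Then the transfer
$f^!\co\mathcal O_n(X;w)_{(p)}\to\mathcal O_n(X';f^*w)_{(p)}$ is
injective.
\end{prop}
\begin{demo}
Both $f^!$ and $f_*$ preserve the subgroups $\Omega^+$. The composite
$f_*f^!$ acts on the $E^2$-term of the Atiyah-Hirzebruch spectral
sequence as multiplication by the degree. So it is an automorphism of
$\Omega_n(X;w)_{(p)}$. It therefore induces a surjective endomorphism
of the finitely generated $\bZ_{(p)}$-module $\mathcal O_n(X;w)_{(p)}$,
and such an endomorphism is injective.
\end{demo}

\begin{thm}\label{thm:sylow}
For every finite group $G$ there is an integer $N(G)\ge5$ with the
following property. Let $M$ be a closed connected totally non-spin
manifold of dimension $\ge N(G)$ with fundamental group $G$. Then $M$
admits a metric of {\psc} if and only if, for each odd prime $p$
dividing $|G|$, the cover $M_p$ corresponding to a Sylow $p$-subgroup
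admits one.
\end{thm}
\begin{demo}
Necessity is clear. For sufficiency, let $N(G)\ge5$ be as in Theorem
\ref{thm:borel}, with $Y$ a point. The class of $M$ in
$\mathcal O_n(BG;w)$ vanishes at $2$ by that theorem. If $p$ is an odd
prime dividing $|G|$, it vanishes at $p$ by Proposition
\ref{prop:transfer} and the hypothesis on $M_p$. For any other odd
prime we use the universal cover, which admits a metric of {\psc} by
\cite{GL}, Corollary C. So the class is zero, and Theorem
\ref{thm:bordism} applies.
\end{demo}

\begin{cor}\label{cor:main}
Let $G$ be a finite $2$-group. Every closed connected totally non-spin
manifold of dimension $\ge N(G)$ with fundamental group $G$, orientable
or not, admits a metric of \psc.
\end{cor}

\begin{cor}\label{cor:abelian}
Let $G$ be a finite group whose Sylow $p$-subgroups are abelian for all
odd $p$. Then Question \ref{quest:psc} has a positive answer for $G$ in
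all sufficiently large dimensions. In particular, this holds for every
finite abelian group.
\end{cor}
\begin{demo}
Hanke (\cite{Han21}, Theorem 1.1 and the remark following it) proved
the following. A closed connected non-spin manifold of dimension
$n\ge5$ admits a metric of {\psc} if its fundamental group is abelian,
of odd order, and generated by fewer than $n$ elements. For large $n$
this applies to every $M_p$ in Theorem \ref{thm:sylow}.
\end{demo}

Because Theorem \ref{thm:borel} allows any finite $G$-complex, it also
applies to infinite groups.

\begin{thm}\label{thm:infinite}
Let $\pi$ be a group that has a torsion-free subgroup of finite index,
and whose finite subgroups are all $2$-groups. Suppose there is a
contractible $\pi$-CW complex $E$ with finite isotropy groups and
finitely many orbits of cells. Then every closed connected totally
non-spin manifold of sufficiently large dimension with fundamental
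group $\pi$ admits a metric of \psc.
\end{thm}
\begin{demo}
Choose a torsion-free normal subgroup $\pi'$ of finite index. Put
$G=\pi/\pi'$ and $Y=E/\pi'$. Then $B\pi\simeq Y_{hG}$, so
$\mathcal O_n(B\pi;w)_{(2)}=0$ for large $n$ by Theorem
\ref{thm:borel}.

At an odd prime $p$, Proposition \ref{prop:transfer} lets us replace
$\pi$ by $\ker w$, so we may assume $w=0$. The isotropy groups of $E$
are $2$-groups, so $H_n(B\pi;\bZ_{(p)})=0$ for $n>\dim E$. By the
theorem of Jung and F\"uhring (\cite{RS}, \cite{Fuh}), the kernel of
$u$ on $\Omega^{SO}_n(X)[\frac12]$ lies in
$\Omega_n^+(X;0)[\frac12]$ for any $X$. Hence
$\mathcal O_n(B\pi;w)_{(p)}=0$ for $n>\dim E$. Now apply Theorem
\ref{thm:bordism}.
\end{demo}

\begin{rem}
The only non-explicit step in determining $N(G)$ is Theorem
\ref{thm:reduction}, and for abelian $2$-groups it can be bypassed. Let
$G=\prod_{i=1}^s\bZ/2^{r_i}$, let $\chi_i$ be a faithful character of
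the $i$-th factor, and put $W=\prod_iS(r_i\chi_i^2)$. The Euler classes
$(2c_1(\chi_i))^{r_i}$ vanish, so $W_{hG}\to BG$ is surjective on
twisted homology. As in the proof of Theorem \ref{thm:reduction},
$W_{hG}$ is a standard space with $s$ factors, over a manifold of
dimension $b=\sum_i(2r_i-1)$. So one can take $N(G)=2^ms+b+s+1$, for
any $m\ge2$ satisfying (\ref{eq:m}).
\end{rem}

\begin{rem}
Let $M^n$ be any closed connected manifold, spin or not, whose
fundamental group is a finite $2$-group $G$, with $n\ge N(G)$. By
Corollary \ref{cor:main}, the connected sum of $M$ with the non-trivial
linear $S^{n-2}$-bundle over $S^2$ admits a metric of \psc. For a spin
manifold $M$ itself, our method gives no conclusion. The total spaces
of the reflection families need not be spin, and we know of no
substitute for $\sigma$ in spin bordism.
\end{rem}

\end{document}
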